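\documentclass[12pt]{article}

\usepackage{a4wide,amsmath,amsthm,amsfonts,amssymb,mathrsfs,enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\Co{{\mathcal C}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\K{{\mathcal K}}
\def\M{{\mathcal M}}
\def\P{{\mathcal P}}
\def\e{\varepsilon}
\def\s{\sigma}
\def\z{\zeta}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\Sch}{\mathscr{S}}
\newcommand{\Ffin}{\F_{\mathrm{fin}}}
\newcommand{\Fc}{\F_{\mathrm{c}}}
\newcommand{\WR}{W_{\mathrm R}}
\newcommand{\WL}{W_{\mathrm L}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ima}{\mathrm{i}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\supp}{supp}

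\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Longo-Witten endomorphisms and an interacting\\ Haag-Kastler net in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The reconstruction of local nets from Longo-Witten endomorphisms is carried out for interacting models in $2+1$ dimensions. On the null plane Fock space of free bosons and fermions we define, without cutoffs or counterterms, the supercharge of the $\mathcal N=2$ Wess-Zumino model with real masses and a weak cubic superpotential. Its Laplacian generates a semigroup of Longo-Witten endomorphisms of the free wedge algebra. The resulting theory is Poincar\'e covariant and strictly local, satisfies the Wightman axioms and has a mass gap.

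For the XYZ superpotential we show also that there are isolated mass shells and that the S-matrix is nontrivial.
\end{abstract}

\tableofcontents

\section{Introduction}\label{introduction}
The operator-algebraic approach to constructing quantum field models starts from the von Neumann algebra of a wedge and obtains local observables from intersections \cite{Borchers92}. It has succeeded for integrable models in two dimensions \cite{Lechner08, Tanimoto14, AL17}. In higher dimensions, deformation methods give interacting wedge algebras \cite{BLS11}, but they have not led to a strictly local net. Bischoff and Tanimoto \cite[Section 5]{BT15} proposed a route which does not depend on integrability, following Schroer's lightfront holography \cite{Schroer05} and an idea of Longo. One fixes the algebras on a lightray and looks for the missing lightlike translation among the Longo-Witten endomorphisms \cite{LW11} with positive generator. Strict locality is then inherited from the lightray. They left open whether an interacting model can be constructed in this way.

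Here we show that this strategy works, and that it works in $2+1$ dimensions. We take the null plane algebra of finitely many free complex bosons and fermions. For each cubic polynomial which is small and compatible with the masses, we construct a positive generator $Q$ of Longo-Witten endomorphisms. The Hilbert space, the vacuum and the wedge algebra are those of the free field, and the interaction enters only through $Q$. We obtain a supersymmetric Wightman theory and a strictly local, Poincar\'e covariant net with a mass gap (Theorem \ref{th:main}). In Lagrangian terms, this is the $\mathcal N=2$ Wess-Zumino model with real masses. For the polynomial $gz_1z_2z_3$ we prove that Haag-Ruelle scattering is nontrivial (Theorem \ref{th:scattering}). Our results are restricted to weak coupling, and we do not address asymptotic completeness.

There is another approach to three-dimensional models, through Euclidean functional integrals and cluster expansions. It gave the Wightman axioms for the weakly coupled $\phi^4_3$ model \cite{FO76, MS76}; see \cite{Summers12} for a survey. Wess-Zumino models have been constructed in two dimensions on a cylinder \cite{JLW88}. To our knowledge, the present nets are the first interacting, strictly local ones in more than two dimensions which are built from a wedge algebra, and also the first interacting supersymmetric Wightman theories there.

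The construction rests on the fact that the lightfront Hamiltonian is the Laplacian of a nilpotent supercharge, which is much less singular than the Hamiltonian itself. Working with the supercharge is customary in numerical lightfront quantization \cite{MSS95}. Its interaction term involves only mutually commuting fields, as is familiar from the holomorphic-topological twist \cite{ACMV17, CDG23}. We use this to remove the interaction by a non-unitary dressing transformation $\ee^X$ (c.f.\ \cite{Glimm68}). Two estimates then do the main work. First, $X$ can be chosen to be bounded by the particle number, although it is cubic. This determines the closure of the supercharge and controls the mass spectrum. Second, the interaction can be approximated by polynomials which are localized on either side of a cut in the null plane. This gives the endomorphism property. Rotations need not be constructed, because they follow from locality and analyticity, in the spirit of \cite{BEG67}.

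In Section \ref{preliminaries} we introduce free fields on the null plane and their supercharges. Section \ref{supercharge} constructs the interacting supercharge and estimates the mass spectrum. The endomorphism property is proved in Section \ref{endomorphisms}, and the fields and the net are obtained in Section \ref{nets}. Section \ref{scattering} treats scattering. Open problems are discussed in Section \ref{outlook}.

\section{Preliminaries}\label{preliminaries}
All Hilbert spaces are graded by the fermion parity, and $[\,\cdot\,,\cdot\,]$ denotes the graded commutator. Commutation and commutants are understood in the graded sense. The letter $C$ stands for constants which may change from line to line.

\subsection{The null plane and Longo-Witten endomorphisms}
We use coordinates $(t,x,y)$ in which the Minkowski square is $4tx-y^2$. The {\bf null plane} is $\{t=0\}$, the standard right wedge is $\WR=\{t<0,\ x>0\}$, and $\WL=-\WR$. Translations are written as $\ee^{\ima(tQ+xP+yP_y)}$. Thus the energy is $H=(P+Q)/2$ and the mass operator is given by $M^2=PQ-P_y^2$. Let $\B$ be the group generated by the boosts and the null rotations
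\[
(t,x,y)\mapsto(\ee^{-s}t,\ee^s x,y),\qquad (t,x,y)\mapsto(t,\ x+\alpha y+\alpha^2t,\ y+2\alpha t).
\]
It preserves the null plane. The images of $\WR$ under $\B$ are the wedges $\{t<0,\ x-\alpha y+\alpha^2t>0\}$. By maximizing over $\alpha$, one sees that every spacelike vector with $t<0$ lies in one of them.

Suppose that a von Neumann algebra $\M$ for $\WR$, the vacuum $\Omega$ and the generators $P,P_y$ are given. A {\bf Longo-Witten generator} is a positive self-adjoint operator $Q$ which commutes with $P$ and $P_y$, annihilates $\Omega$ and satisfies $\Ad\ee^{-\ima tQ}(\M)\subset\M$ for $t\ge0$.

\subsection{Free fields on the null plane}\label{free}
We fix nonzero real numbers $\s_1,\dots,\s_n$, the {\bf real masses}, and put $m=\min_j|\s_j|$. Momenta are denoted by $\z=(p,k)$. Let $\F$ be the Fock space with bosonic annihilators $a_j,c_j$ and fermionic annihilators $b_j,d_j$, each over $L^2(\RR_+\times\RR,\mathrm{d}\z)$. We call the quanta of $a_j,b_j$ {\bf particles} and those of $c_j,d_j$ {\bf antiparticles}. Their total number is $N$, with eigenspaces $\F_r$ and eigenprojections $E_r$. The operators $P,P_y$ are the second quantizations of $p,k$. The charge $Z$ is $\s_j$ for a particle and $-\s_j$ for an antiparticle of species $j$.

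We write $\Ffin$ for the algebraic sum of the $\F_r$, and $\Fc$ for the span of $\Omega$ and the products of wave functions in $C_c^\infty(\RR_+\times\RR)$. The fields are
\[
\phi_j(\z)=|p|^{-\frac12}\begin{cases}a_j(\z)^*&p>0\\ c_j(-\z)&p<0\end{cases},\qquad
\psi_j(\z)=\begin{cases}b_j(\z)^*&p>0\\ d_j(-\z)&p<0\end{cases}.
\]
For $f\in\Sch(\RR^2)$ they are smeared with $\hat f(\z)=\int f(x,y)\ee^{\ima(px+ky)}\dd x\dd y$. We have $\|\psi_j(f)\|\le C\|f\|_2$. The field $\phi_j(f)$ is defined for $f\in\partial_x\Sch(\RR^2)$, and it is bounded relative to both $(1+N)^{\frac12}$ and $(1+P)^{\frac12}$. The group $\B$ acts on $\F$ by second quantized boosts $L_s$ and null rotations $R_\alpha$, with $\Ad L_s(P)=\ee^sP$ and $\Ad R_\alpha(P_y)=P_y+\alpha P$. Both fields are covariant, with boost weight $0$ for $\phi_j$ and $\frac12$ for $\psi_j$.

Let $\M_\pm$ be generated by $\psi_j(f)$ and $\exp\ima(\phi_j(\partial_xf)+\phi_j(\partial_xf)^*)$ with $\supp f\subset\{\pm x>0\}$. These are the wedge algebras of free fields with masses $|\s_j|$ (see \cite{Driessler77, MTW22}). We use the following standard facts. The vacuum is cyclic and separating for $\M_\pm$, and each of the two algebras is the commutant of the other (for fermions see \cite{Foit83}). The second quantization $Q_0$ of $(k^2+\s_j^2)/p$ is a Longo-Witten generator for $\M_+$, because $\ee^{-\ima t(k^2+\s_j^2)/p}$ is an inner function of $p$ for $t\ge0$ \cite{LW11}.

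\subsection{Supercharges}\label{complexes}
By a {\bf supercharge} we mean an odd, closed, densely defined operator $D$ whose range lies in its kernel. Then
\[
S_\theta=\ee^{\ima\theta}D+\ee^{-\ima\theta}D^*
\]
is self-adjoint on $\Dom D\cap\Dom D^*$, and its square is the {\bf Laplacian} $D^*D+DD^*$ \cite{BL92}.

We say that supercharges $D_\nu$ {\bf converge} to $D$ if every point in the graph of $D$ is a limit of points in the graphs of $D_\nu$, and the same holds for the adjoints. In this case the projections onto the graphs converge strongly. Their matrix elements give strong convergence of $(1+D_\nu^*D_\nu)^{-1}$, $(1+D_\nu D_\nu^*)^{-1}$, $D_\nu(1+D_\nu^*D_\nu)^{-1}$ and its adjoint. Hence the operators $S_\theta$ converge in the strong resolvent sense.

\subsubsection*{The free supercharges}
For functions $\lambda_j(\z)$ we put $\Theta(\lambda)=\sum_j\int\lambda_j(\z)\phi_j(\z)\psi_j(\z)^*\dd\z$. This is the second quantization of an odd one-particle operator, and
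\[
[\Theta(\lambda),\psi_j]=\lambda_j\phi_j,\qquad [\Theta(\lambda)^*,\phi_j]=p^{-1}\bar\lambda_j\psi_j,\qquad
[\Theta(\lambda),\phi_j]=[\Theta(\lambda)^*,\psi_j]=0.
\]
With $\ell_j(\z)=k+\ima\s_j$ we define
\[
D_0=\Theta(\ell),\qquad K=\Theta(p)^*,\qquad h=\Theta(|p|/\bar\ell)^*.
\]
These are supercharges. They and their adjoints commute with $N$ and have $\Fc$ as an invariant core. Writing $A=P_y+\ima Z$, we have
\begin{gather}
[D_0,D_0^*]=Q_0,\qquad [K,K^*]=P,\qquad [D_0,K]=A,\qquad \Ad R_\alpha(D_0)=D_0+\alpha K^*,\label{eq:free}\\
[D_0,h]=N,\qquad hh^*+h^*h\le m^{-2}P.\label{eq:homotopy}
\end{gather}

\section{The interacting supercharge}\label{supercharge}
As an input we take a {\bf superpotential} $w(z)=\sum w_{ijl}z_iz_jz_l$ with complex coefficients, such that $w_{ijl}=0$ unless $\s_i+\s_j+\s_l=0$. Throughout the paper we assume
\begin{equation}\label{eq:weak}
\e:=24\sqrt{\pi/m}\,\sum|w_{ijl}|\le\tfrac12.
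\end{equation}

\subsection{The vertex and its primitive}
A {\bf holomorphic cubic} is a finite sum of expressions
\[
\int u(\z_1,\z_2,\z_3)\,\Phi_1(\z_1)\Phi_2(\z_2)\Phi_3(\z_3)\dd\z_1\dd\z_2\dd\z_3,
\]
where each leg $\Phi_r$ is some $\phi_j$ or $\psi_j$. The kernel $u$ is locally bounded on $\{p_1p_2p_3\ne0\}$, apart from a possible factor $\delta(\sum p_r)$ or $\delta(\sum\z_r)$. Such an expression creates only particles and annihilates only antiparticles.

Let $\E$ be the algebraic tensor product of the space of all sequences of locally square integrable wave functions of particles with the antiparticle part of $\Fc$. Holomorphic cubics act on $\E$ and {\it commute with each other}. Their exponentials are finite sums in each component. The operators $D_0,K,K^*,h$ also act on $\E$, and algebraic identities below are meant on this space. Every statement about holomorphic cubics has a mirror image for their adjoints. In it particles and antiparticles exchange their roles, and the proof is the same.

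Let $e_r$ be the operation on kernels which replaces $\phi$ by $\psi$ on the $r$-th leg, with the Koszul sign, and let $e_r^*$ be the reverse operation. They satisfy the canonical anticommutation relations, and
\[
\ad K=e_1+e_2+e_3,\qquad \ad D_0=\sum_r\ell^{(r)}e_r^*,
\]
where $\ell^{(r)}$ is the value of $\ell$ on the $r$-th leg. We put
\[
\mathsf w=\sum w_{ijl}\int\delta(\z_1+\z_2+\z_3)\,\phi_i(\z_1)\phi_j(\z_2)\phi_l(\z_3)\dd\z_1\dd\z_2\dd\z_3,\qquad V=[K,\mathsf w].
\]
The {\bf vertex} $V$ is a multiple of $\sum_j\int\psi_j\,\partial_jw(\phi)\dd x\dd y$, and $D_0+V$ is the formal lightfront supercharge of the Wess-Zumino model. Since $\sum_r\ell^{(r)}=0$ on the support of the kernel, we have $[D_0,V]=0$.

For $w\neq 0$ the vertex does not map $\Fc$ into $\F$, but it has a primitive which does. Let $1_r$ be the characteristic function of the set where $|p_r|$ is the smallest of $|p_1|,|p_2|,|p_3|$. We define
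\[
X=\sum_r\frac{1_r}{\ell^{(r)}}\,e_rV=\sum_{r\ne s}\frac{1_r}{\ell^{(r)}}\,e_re_s\mathsf w .
\]

\begin{lemma}\label{lm:X}
It holds that $[D_0,X]=V$, and $X$ commutes with $K,P,P_y,Z$ and the boosts. Furthermore $X=X_++X_-$, where $X_\pm$ changes $N$ by $\pm1$ and
\begin{equation}\label{eq:Xbound}
|\<\eta,X_\pm\xi\>|\le\frac\e2\,\|N^{\frac12}\eta\|\,\|N^{\frac12}\xi\|.
\end{equation}
Each of $X_\pm$ creates at least one particle and annihilates at least one antiparticle.
\end{lemma}
\begin{proof}
The relations with $D_0$ and $K$ follow from $[D_0,V]=[K,V]=0$ and $\sum_r1_r=1$. The other symmetries are visible on the kernel. As $p_1+p_2+p_3=0$, either one or two of the $p_r$ are positive. This gives the decomposition and the last statement.

There are six pairs $(r,s)$ and it is enough to consider $(1,2)$. Apart from the coefficient $\pm w_{ijl}$, this term is
\[
\int\psi_i(\z_1)Y(\z_1)\dd\z_1,\qquad
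Y(\z_1)=\frac1{\ell_i(\z_1)}\int1_1\,\psi_j(-\z_1-\z_3)\phi_l(\z_3)\dd\z_3 .
\]
Since $|p_1|$ is the smallest, $p_2$ and $p_3$ have opposite signs. Thus $Y(\z_1)$ is the second quantization of a bounded odd one-particle operator $y(\z_1)$, a weighted shift. Consequently $Y^*Y+YY^*$ is the second quantization of $y^*y+yy^*$, which is a multiplication operator.

We integrate this operator over $\z_1$. The $k_1$-integral gives $\int|\ell_i|^{-2}\dd k_1\le\pi/m$. The remaining integral is $\int1_1|p_3|^{-1}\dd p_1$. At fixed boson momentum $p_3$ it is at most $2$. At fixed fermion momentum $p_2$ it is at most $4$, because $|p_1|\le|p_2|\le2|p_3|$. Hence
\[
\int\left(Y(\z_1)^*Y(\z_1)+Y(\z_1)Y(\z_1)^*\right)\mathrm{d}\z_1\le\frac{4\pi}mN.
\]
The contributions to $\<\eta,X_+\xi\>$ and $\<\eta,X_-\xi\>$ are respectively
\[
\int_{p_1>0}\<b_i(\z_1)\eta,Y(\z_1)\xi\>\dd\z_1,\qquad -\int_{p_1<0}\<Y(\z_1)^*\eta,d_i(-\z_1)\xi\>\dd\z_1,
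\]
and the Cauchy-Schwarz inequality gives \eqref{eq:Xbound}.
\end{proof}

\subsection{The closure of the supercharge}
By Lemma \ref{lm:X}, $X$ and $X^*$ act on $\Ffin$. On $\F_r$ their powers higher than $r$ vanish, and the lower powers take values in $\{N\le2r\}$. Therefore $\ee^{\pm X}$ and $\ee^{\pm X^*}$ are bijections of $\Ffin$, and
\begin{equation}\label{eq:expbound}
\|\ee^{\pm X}E_r\|\le\ee^{3\e r},\qquad \|\ee^{\pm X^*}E_r\|\le\ee^{3\e r}.
\end{equation}
On $\E$ we have $D_0+V=\ee^{-X}D_0\ee^X$. This leads us to two densely defined operators, which are formal adjoints of each other:
\[
\ee^{-X}D_0\ee^X\ \text{ on }\ \Co=\ee^{-X}\Fc,\qquad \ee^{X^*}D_0^*\ee^{-X^*}\ \text{ on }\ \Co_*=\ee^{X^*}\Fc .
\]
We let $D$ be the adjoint of the second one. We will also use the dressed number operator
\[
\tilde N=\ee^{-X}N\ee^X=N+X_+-X_-.
\]
The expansion terminates because $X_+$ and $X_-$ commute.

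\begin{proposition}\label{pr:closure}
The operator $D$ is a supercharge with core $\Co$, and $\Co_*$ is a core for $D^*$. More precisely, let $s,s'\in\{0,\frac12,1\}$. Every pair $(\xi,D\xi)$ in $\Dom N^s\oplus\Dom N^{s'}$ is a limit, in the norm of that space, of such pairs with $\xi\in\Co$. The graph of $D$ is invariant under $\ee^{-\tau\tilde N}$, $\tau\ge0$. The same statements hold for $D^*,\Co_*,\tilde N^*$.
\end{proposition}
\begin{proof}
By \eqref{eq:weak} and \eqref{eq:Xbound}, $\tilde N-N$ is $N$-bounded with a bound less than $1$, both as an operator and as a form. Hence $\tilde N$ is m-sectorial on $\Dom N$ \cite{Kato}. The semigroup $\ee^{-\tau\tilde N}$ is strongly continuous and holomorphic on $\F$ and on $\Dom N$, and by interpolation on $\Dom N^{\frac12}$.

On $\Ffin$ this semigroup equals $\ee^{-X}\ee^{-\tau N}\ee^X$, and its adjoint equals $\ee^{X^*}\ee^{-\tau N}\ee^{-X^*}$. The latter preserves $\Co_*$ and commutes with $\ee^{X^*}D_0^*\ee^{-X^*}$ there. Taking adjoints, we see that $\ee^{-\tau\tilde N}$ preserves the graph of $D$.

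Put $T_r=(\ee^{X^*}E_r)^*$ and $\Pi_r=\ee^{-X}T_r$. By \eqref{eq:expbound}, for $\tau>6\e$ we have
\[
\ee^{-\tau\tilde N}=\sum_r\ee^{-\tau r}\Pi_r,
\]
with norm convergence as operators from $\F$ to $\Dom N$. Let $\xi\in\Dom D$. Testing against $\ee^{X^*}(\Fc\cap\F_r)$ gives $T_r\xi\in\Dom D_0$ and $D_0T_r\xi=T_rD\xi$.

Let $\mathcal G$ be the closure of the graph of $D|_{\Co}$ in $\Dom N^s\oplus\Dom N^{s'}$. Since $\Fc\cap\F_r$ is a core for $D_0$ on $\F_r$, the pair $(\Pi_r\xi,\Pi_rD\xi)$ lies in $\mathcal G$. Thus $(\ee^{-\tau\tilde N}\xi,\ee^{-\tau\tilde N}D\xi)\in\mathcal G$ for $\tau>6\e$. By analyticity this holds for all $\tau>0$, and the limit $\tau\to0$ gives $(\xi,D\xi)\in\mathcal G$.

Finally, $D$ preserves $\Co$ and $D^2=0$ there, so $D$ is a supercharge. The statements for $D^*$ are the mirror images.
\end{proof}

We define
\[
Q=D^*D+DD^*.
\]
It is positive and self-adjoint, and $Q\Omega=0$ because $X\Omega=X^*\Omega=0$.

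\begin{proposition}\label{pr:covariance}
The operator $Q$ commutes with $P,P_y,Z$ and $K$, and
\begin{equation}\label{eq:covariance}
\Ad L_s(Q)=\ee^{-s}Q,\qquad \Ad R_\alpha(Q)=Q+2\alpha P_y+\alpha^2P,\qquad M^2\ge Z^2.
\end{equation}
On vectors in $\Dom D$ with bounded spectrum of $P,P_y,Z$ it holds that
\begin{equation}\label{eq:susy}
[D,K]=A,\qquad [D,K^*]=0,\qquad \Ad R_\alpha(D)=D+\alpha K^*.
\end{equation}
\end{proposition}
\begin{proof}
By Lemma \ref{lm:X}, $D$ commutes with $P,P_y,Z$, and $\Ad L_s(D)=\ee^{-s/2}D$. For the same reason $[D,K]=A$ holds on $\Co$. It extends by closure, because $K$ and $A$ are bounded on the spectral subspaces in question.

The operator $X$ is not invariant under $R_\alpha$, but $V$ is. Hence $\Ad R_\alpha(D)$ acts on its core $R_\alpha\Co\subset\E\cap\Ffin$ as $D_0+\alpha K^*+V$. For $\xi$ in this core we get $(D_0+V)\xi\in\Ffin$, and so $D_0\ee^X\xi=\ee^X(D_0+V)\xi\in\Ffin$. It follows that $\ee^X\xi\in\Dom D_0$, $\xi\in\Dom D$ and $D\xi=(D_0+V)\xi$. Thus $\Ad R_\alpha(D)\subset D+\alpha K^*$ on every subspace of bounded $P$. The mirror argument gives the same inclusion for the adjoints, so equality holds. In particular $D+\alpha K^*$ is nilpotent, which means that $K^*$ preserves $\Dom D$ and $[D,K^*]=0$.

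The relations \eqref{eq:susy} and their adjoints imply that $K$ commutes with $Q$. They also show that the Laplacian of $D+\beta K^*$, $\beta\in\CC$, is
\[
Q+\bar\beta A+\beta A^*+|\beta|^2P.
\]
For real $\beta$ this gives the formula for $\Ad R_\alpha(Q)$. Its positivity for all $\beta$ gives $PQ\ge A^*A$.
\end{proof}

Hence $\ee^{\ima(tQ+xP+yP_y)}$, $L_s$ and $R_\alpha$ form a representation of $\B\ltimes\RR^3$ which satisfies the spectrum condition.

\subsection{Particle number and mass spectrum}
Using the total momentum $(p,k)$ and the relative variables $p_r/p$ and $k_r-kp_r/p$, we identify
\[
\F\ominus\CC\Omega=L^2(\RR_+\times\RR)\otimes\K .
\]
The operators $P,P_y,L_s,R_\alpha$ act irreducibly on the first factor. Therefore $N$ and $M$ act on $\K$. The subspace $E_1\K$ has dimension $4n$.

\begin{proposition}\label{pr:number}
There is a numerical constant $C$ such that every $\xi\in\K$ in the domain of $M$ satisfies
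\begin{equation}\label{eq:number}
(1-\e)\|N^{\frac12}\xi\|^2\le m^{-1}\|M\xi\|\left(\|\xi\|+C\e\|N^{\frac12}\xi\|\right)<\infty.
\end{equation}
\end{proposition}
\begin{proof}
We prove this on the subspace $\{P\le1\}$ of $\F$, with $Q^{\frac12}$ in place of $M$. The claim follows by concentrating the total momentum at $(1,0)$.

Put $\tilde h=\ee^{-X}h\ee^X=h+[h,X]$, and let $Y$ be one of the cubic monomials $[h,X_\pm]$. By \eqref{eq:homotopy} and \eqref{eq:Xbound}, $Y$ and $Y^*$ are bounded by $C\e m^{-1}P^{\frac12}$ on $\F_1$ and $\F_2$. Since $Y$ is odd, the terms of degree six cancel in the Wick expansion of $Y^*Y+YY^*$. What remains is the sum of a one-body and a two-body operator. These can be read off on $\F_1$ and $\F_2$, so they are bounded by $C\e^2m^{-2}p$ and $C\e^2m^{-2}(p_1+p_2)$. Summing over pairs gives $Y^*Y+YY^*\le C\e^2m^{-2}NP$. For $P\le1$ we conclude that
\begin{equation}\label{eq:htilde}
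\left(\|\tilde h\xi\|^2+\|\tilde h^*\xi\|^2\right)^{\frac12}\le m^{-1}\left(\|\xi\|+C\e\|N^{\frac12}\xi\|\right).
\end{equation}

Let $\xi\in\Dom D\cap\Dom D^*$ and $u=(1+\tau\tilde N)^{-1}\xi$. By Proposition \ref{pr:closure} we have $Du=(1+\tau\tilde N)^{-1}D\xi$, and the identity $\tilde N=[D,\tilde h]$ extends from $\Co$ to $u$. As $\xi=u+\tau\tilde Nu$, we obtain
\begin{equation}\label{eq:virial}
(1-\e)\|N^{\frac12}u\|^2\le\mathrm{Re}\,\<\xi,\tilde Nu\>=\mathrm{Re}\left(\<D^*\xi,\tilde hu\>+\<\xi,\tilde hDu\>\right).
\end{equation}
If $D\xi=0$, the last term vanishes. Then \eqref{eq:htilde} bounds $\|N^{\frac12}u\|$ uniformly in $\tau$, so $\xi\in\Dom N^{\frac12}$. The mirror argument applies if $D^*\xi=0$.

A general $\xi$ is the sum of its projections onto $\ker D$ and $(\ker D)^\perp\subset\ker D^*$, so it also lies in $\Dom N^{\frac12}$. We can now write the last term of \eqref{eq:virial} as $\<\tilde h^*\xi,Du\>$ and let $\tau\to0$. The Cauchy-Schwarz inequality and \eqref{eq:htilde} complete the proof.
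\end{proof}

\begin{corollary}\label{cr:gap}
With a numerical constant $C$, the following hold.
\begin{enumerate}[{(}1{)}]
\item $m\|N^{\frac12}\xi\|\le(1+C\e)\|M\xi\|$. In particular, there is a mass gap.
\item If $\mu<2m(1-C\e)$, then $E_1$ is injective on the spectral subspace $\{M\le\mu\}$ of $\K$. Hence this subspace has dimension at most $4n$.
\end{enumerate}
\end{corollary}
\begin{proof}
On $\K$ we have $\|\xi\|\le\|N^{\frac12}\xi\|$, so \eqref{eq:number} gives (1). For a unit vector with $M\le\mu\le 2m$ we use $\|N^{\frac12}\xi\|\le\|N^{\frac12}\xi\|^2$ in \eqref{eq:number}. This gives $(1-C\e)\|N^{\frac12}\xi\|^2\le\mu/m$. Hence $\|N^{\frac12}\xi\|^2<2$ and $E_1\xi\ne0$.
\end{proof}

\section{Longo-Witten endomorphisms from the supercharge}\label{endomorphisms}
We approximate $D$ by supercharges whose interaction is the sum of two parts, one affiliated with $\M_+$ and the other with $\M_-$. These approximations preserve neither the translations nor the vacuum. This does no harm, because we already know the symmetries of the limit.

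\subsection{Split interactions}
Let $Y$ be an operator of definite parity with a formal adjoint $Y^\dagger$ on the same domain. We say that $Y$ {\bf commutes weakly} with a bounded operator $a$ of definite parity if $\<Y^\dagger\eta,a\xi\>=\pm\<\eta,aY\xi\>$ on this domain, with the sign given by the grading.

\begin{definition}\label{df:causal}
An odd self-adjoint operator $S$ is {\bf causal} if the following hold for both signs.
\begin{enumerate}[{(}1{)}]
\item $\Ad\ee^{\mp\ima tS^2}(\M_\pm)\subset\M_\pm$ for $t\ge0$.
\item Let $a\in\M_\pm$ have definite parity, $f\in C_c^\infty(\RR_+)$ and $a_f=\int f(t)\Ad\ee^{\mp\ima tS^2}(a)\dd t$. Then $[S,a_f]$, defined on $\Dom S^2$, commutes weakly with $\M_\mp$.
\end{enumerate}
\end{definition}

Causality is preserved by strong resolvent limits. This is clear for (1). For (2), put $G=(1+S^2)^{-1}$ and note that
\[
[S,a_f]G=SG\left(a_f+[S^2,a_f]G\right)\mp a_fSG,
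\]
where the sign depends on the parity of $a$ and $[S^2,a_f]$ is a multiple of $a_{f'}$. All factors converge strongly together with their adjoints.

A {\bf split polynomial} is a finite sum of monomials $\psi_i(\partial_xf_1)\phi_j(\partial_xf_2)\phi_l(\partial_xf_3)$. In each monomial the three Schwartz functions are required to be all supported in $\{x>0\}$ or all in $\{x<0\}$.

\begin{lemma}\label{lm:split}
Let $V'$ be a split polynomial with $[D_0,V']=0$. The closure $D'$ of $D_0+V'$ on $\Fc$ is a supercharge, and $\Fc$ is a core for its adjoint. The operators $\ee^{\ima\theta}D'+\ee^{-\ima\theta}D'^*$ are causal.
\end{lemma}
\begin{proof}
The operators $V'$ and $V'^*$ are $(N+1)$-bounded and change $N$ by at most $3$. Let $\vartheta\in C_c^\infty(\RR)$ be equal to $1$ near $0$. Their commutators with $\vartheta(N/\nu)$ are uniformly bounded and tend strongly to zero as $\nu\to\infty$.

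Put $S^0=\ee^{\ima\theta}D_0+\ee^{-\ima\theta}D_0^*$ and $B=\ee^{\ima\theta}V'+\ee^{-\ima\theta}V'^*$. These cutoffs show that the minimal and maximal operators agree for $D_0+V'$, for its formal adjoint and for $S^0+B$. Since $(D_0+V')^2=0$ on $\Fc$, it remains only to show that the closure of $S^0+B$ is causal.

Let $\mathfrak A_\pm$ be the $*$-algebra of those $a\in\M_\pm$ which preserve $\Dom S^0$ and for which $[S^0,a]$ extends to an element of $\M_\pm$. Let $\Phi$ and $\Psi$ be a real Bose and a real Fermi field, with test functions $\partial_xf$, $\supp f\subset\{\pm x>0\}$. Then $[S^0,\Phi]$ is a bounded Fermi field in $\M_\pm$, so $\ee^{\ima s\Phi}\in\mathfrak A_\pm$. Moreover $\Phi'=[S^0,\Psi]$ is again a Bose field of this kind. It follows that
\[
s^{-1}\sin(s\Phi)\in\mathfrak A_\pm,\qquad \Psi\,\frac{\sin(s\Phi')}{s\Phi'}=\frac\Psi2\int_{-1}^1\ee^{\ima ss'\Phi'}\dd s'\in\mathfrak A_\pm
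\]
(c.f.\ the mollifiers in \cite{BG07}). As $s\to0$, products of these operators converge on $\Ffin$ to the corresponding products of fields. Thus $\mathfrak A_\pm$ is strongly dense in $\M_\pm$. Furthermore, $S^0+B$ is a limit on a core of operators $S=S^0+B_++B_-$ with odd self-adjoint $B_\pm\in\mathfrak A_\pm$. Hence it suffices to treat such $S$.

As $B_+$ and $B_-$ anticommute, we have the identity of forms
\[
S^2=Q_0+H_++H_-,\qquad H_\pm=[S^0,B_\pm]+B_\pm^2\in\M_\pm .
\]
The operators $H_\pm$ are even, so property (1) follows from the Trotter formula. For (2), let $a'\in\mathfrak A_\mp$. Both $a_f$ and $a'$ preserve $\Dom S$, and $a_f$ commutes with $a'$ and with $[S,a']\in\M_\mp$. The Jacobi identity gives $[[S,a_f],a']=0$, and weak commutation extends to $\M_\mp$ by density.
\end{proof}

\subsection{Approximation of the vertex}
We fix a countable family of wave functions of the form $f_1(p)f_2(k)$ in $C_c^\infty(\RR_+\times\RR)$. We choose it so that its span is an invariant core for $D_0$ and $D_0^*$ on $\F_1$. Products of these wave functions, including $\Omega$, are called {\bf elementary vectors}.

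For a holomorphic cubic $Y$, let $Y^{(r)}$ be the part which annihilates $r$ antiparticles and creates $3-r$ particles. For an elementary vector $\xi$ of $r$ antiparticles we define the seminorm
\[
|Y|_\xi=\|Q_0^{-\frac12}Y^{(r)}\xi\|\quad(r=0,1,2),\qquad |Y|_\xi=|\<\Omega,Y^{(3)}\xi\>|\quad(r=3).
\]
Their mirror images are defined with $Y^*$ and vectors of particles.

\begin{lemma}\label{lm:approx}
There are split polynomials $V_\nu$ with $[D_0,V_\nu]=0$ which converge to $V$ in all these seminorms and their mirror images.
\end{lemma}
\begin{proof}
It is enough to approximate in finitely many seminorms at a time. Each step below applies simultaneously to the mirror images.

Let $\mathsf w[u,v]$ be obtained from $\mathsf w$ by replacing $\delta(\sum\z_r)$ with $u(p_1,p_2,p_3)v(k_1,k_2,k_3)$. We put
\[
V[u,v]=\ad D_0\left(\frac{e_1(e_2+e_3)}{\ell^{(1)}}\,\mathsf w[u,v]\right)
=\left(e_1+e_2+e_3-\frac{k_1+k_2+k_3}{\ell^{(1)}}\,e_1\right)\mathsf w[u,v].
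\]
This commutes with $D_0$ for all $u,v$, and it equals $V$ for $u=\delta(\sum p_r)$, $v=\delta(\sum k_r)$.

Suppose that $v$ is smooth and compactly supported. Each term has two bosonic legs, and $Q_0\ge m^2\sum1/p_r$, where the sum runs over the created particles. Hence for $r\le2$ the square of $|V[u,v]|_\xi$ is bounded by finitely many terms
\begin{equation}\label{eq:weights}
C\int_{\RR_+^{3-r}}|u_\xi(p)|^2\mu_r(p)\dd p .
\end{equation}
Here $u_\xi$ is $u$ integrated against functions in $C_c^\infty(\RR_-)$ in $r$ of its variables, and
\[
\mu_0=\frac{p_1+p_2+p_3}{p_1p_2+p_2p_3+p_3p_1},\qquad \mu_1=1+\frac1{p_1+p_2},\qquad \mu_2=1+p_1 .
\]
The integral of $\mu_0$ over the simplex $\sum p_s=p$ is a finite multiple of $p$. For $\mu_1$ and $\mu_2$ it is $1+p$.

In particular, let $u=\hat\gamma(\sum p_r)/2\pi$ for a function $\gamma(x)$. Then the seminorms are bounded by finitely many terms of the form
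\begin{equation}\label{eq:sobolev}
C\|\gamma\|_{\dot H^{1/2}}\quad(r=0),\qquad C\|\gamma f\|_{H^{1/2}}\quad(r=1,2),\qquad C\left|\int\gamma f\dd x\right|\quad(r=3),
\end{equation}
with Schwartz functions $f$ which depend on $\xi$. The kernel $\delta(\sum p_r)$ corresponds to $\gamma=1$.

{\it Step 1: the transverse direction.} We keep $\gamma=1$, so that the parts with $r=0$ and $r=3$ vanish. The seminorms of $V$ are finite, because $V^{(r)}\xi=D_0X^{(r)}\xi-X^{(r)}D_0\xi$ and $Q_0\ge m^2/P$ on $\F\ominus\CC\Omega$. By dominated convergence we may multiply $\delta(\sum k_r)$ by $\prod_r\vartheta(k_r/\Lambda)$ with large $\Lambda$, where $\vartheta$ is a cutoff function as before.

Next we replace $\delta(\sum k_r)$ by a smooth approximate identity. Then we approximate the resulting $v\in C_c^\infty(\RR^3)$ by a finite sum of products of functions in $C_c^\infty(\RR)$. After contraction with at least one wave function, both approximations are uniform in $k$ and have supports in a fixed compact set. By \eqref{eq:weights} they converge in the seminorms. From now on $v$ is fixed.

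{\it Step 2: cutting at $0$ and at $\infty$.} Let $\gamma_J(x)=\vartheta(J^{-1}\log|x|)$. This function has compact support in $\RR\setminus\{0\}$, and it tends boundedly to $1$ for $x\ne0$. Substituting $|x|=\ee^s$, we find
\[
\|\gamma_J\|_{\dot H^{1/2}}^2=C\iint\frac{|\gamma_J(x)-\gamma_J(x')|^2}{(x-x')^2}\dd x\dd x'
\le C\iint\frac{|\vartheta(s/J)-\vartheta(s'/J)|^2}{\sinh^2\frac{s-s'}2}\dd s\dd s'\le\frac CJ.
\]
The same double integral and dominated convergence show that $(\gamma_J-1)f\to0$ in $H^{1/2}$ for each Schwartz function $f$. By \eqref{eq:sobolev} we may replace $\gamma=1$ with $\gamma_J$.

{\it Step 3: finite rank.} We multiply $u$ by $\prod_r\hat\rho(sp_r)$, where $\rho\in C_c^\infty(\RR)$ has integral $1$. The error tends to zero as $s\to0$, by dominated convergence in \eqref{eq:weights}. The new kernel is
\[
\frac1{2\pi}\int\gamma_J(x)\prod_r\ee^{\ima p_rx}\hat\rho(sp_r)\dd x,
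\]
and its Riemann sums converge in $\Sch(\RR^3)$. For small $s$, each summand is of the form $\hat f_1(p_1)\hat f_2(p_2)\hat f_3(p_3)$, with all $f_r$ in $C_c^\infty(\RR_+)$ or all in $C_c^\infty(\RR_-)$.

Finally, let $\rho_\pm\in C_c^\infty(\RR_\pm)$ have integral $1$. We replace $\hat f_r(p)$ by $\hat f_r(p)-\hat f_r(0)\hat\rho_\pm(Lp)$, with the sign of the half-line of $f_r$. The error tends to zero as $L\to\infty$, again by dominated convergence. Now each $f_r$ is the derivative of a test function on its half-line, so $V[u,v]$ is a split polynomial.
\end{proof}

\begin{lemma}\label{lm:convergence}
The closures $D_\nu$ of $D_0+V_\nu$ converge to $D$.
\end{lemma}
\begin{proof}
Each part $\Delta_\nu^{(r)}$ of $\Delta_\nu=V_\nu-V$ commutes with $D_0$. For $r\le2$ let $Y_\nu^{(r)}$ be obtained by applying $D_0^*Q_0^{-1}$ to the created particles of $\Delta_\nu^{(r)}$. For $r=3$ put $Y_\nu^{(3)}=-\frac13[h,\Delta_\nu^{(3)}]$. The sum $Y_\nu$ is a holomorphic cubic with two fermionic legs, and $[D_0,Y_\nu]=\Delta_\nu$. Moreover $\|Y_\nu^{(r)}\xi\|\to0$ for each elementary vector $\xi$ of $r$ antiparticles.

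Now let $\xi$ be any elementary vector. Its antiparticle wave functions span a finite-dimensional space, and holomorphic cubics do not enlarge this space. On the vectors which arise, $Y_\nu^{(r)}$ is therefore a finite sum of fixed annihilation monomials, multiplied by creation monomials whose kernels tend to zero in $L^2$. The exponential of $-X-\sum_{r\ge1}Y_\nu^{(r)}$ on $\xi$ is a sum of bounded length. Hence it converges to $\ee^{-X}\xi$, with bounded $N$.

The remaining part $Y_\nu^{(0)}$ is of type $a^*b^*b^*$, and the norm $\e_\nu$ of its kernel tends to zero. In orthonormal bases its adjoint reads $\sum_{i,i'}b(f_{ii'})b_ia_{i'}$ with $\sum\|f_{ii'}\|^2\le C\e_\nu^2$. Since $\|b(f)\|=\|f\|$, the Cauchy-Schwarz inequality gives $\|Y_\nu^{(0)}\eta\|\le C\e_\nu\|(N+3)\eta\|$. Thus the exponential series of $Y_\nu^{(0)}$ converges on each $\F_r$ for large $\nu$, and its sum tends to $1$ in norm there. Altogether,
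\[
\ee^{-X-Y_\nu}\xi\to\ee^{-X}\xi,\qquad (D_0+V_\nu)\ee^{-X-Y_\nu}\xi=\ee^{-X-Y_\nu}D_0\xi\to\ee^{-X}D_0\xi .
\]
The equality holds in $\E$. It shows that $\ee^{-X-Y_\nu}\xi\in\Dom D_\nu$, because $\Fc$ is a core for $D_\nu^*$. By Proposition \ref{pr:closure} the vectors $\ee^{-X}\xi$ span a core for $D$. The mirror argument treats the adjoints.
\end{proof}

Lemmas \ref{lm:split} and \ref{lm:convergence} give the following.

\begin{theorem}\label{th:LW}
The operators $S_\theta=\ee^{\ima\theta}D+\ee^{-\ima\theta}D^*$ are causal. In particular, $Q$ is a Longo-Witten generator for $\M_+$.
\end{theorem}

\section{Wightman fields and the Haag-Kastler net}\label{nets}
In two dimensions, the analogue of Theorem \ref{th:LW} would already give a strictly local net \cite[Theorem 5.1]{BT15}. In three dimensions we still need the rotations and the remaining wedges. We obtain them through pointlike fields.

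\subsection{Interacting fields}
Let $\D=\bigcap_r\Dom H^r$. It is invariant under $\B$, under $D,K$ and under their adjoints. By Corollary \ref{cr:gap} it is contained in $\Dom N^{\frac12}$. We omit the species index.

For $f\in\partial_x\Sch(\RR^2)$ we have $[D,\psi(f)]=\phi(\ell f)$, where $\ell$ acts as a Fourier multiplier. This holds on $\Co$ because $\psi(f)$ commutes with $X$, and it extends to $\D$ by Proposition \ref{pr:closure}. We may therefore define, for all $f\in\Sch(\RR^2)$ and as forms on $\D$,
\[
\phi(f)=[D,\psi(\ell^{-1}f)],\qquad \chi(f)=[D^*,\phi(f)],\qquad F(f)=[D^*,\psi(f)].
\]
By a {\bf field} we now mean one of $\phi,\psi,\chi,F$ or their adjoints. Each field $\Phi$ satisfies
\begin{equation}\label{eq:formbound}
|\<\eta,\Phi(f)\xi\>|\le C\|f\|_2\,\|(1+H)\eta\|\,\|(1+H)\xi\|.
\end{equation}
As $\partial_x\Sch(\RR^2)$ is dense in $L^2$, the relations $[K,\phi]=\psi$, $[K^*,\phi]=0$ and the $\B$-covariance of $\phi$ persist. Also $[D,\phi]=0$.

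For $f\in\Sch(\RR^3)$ we put $\Phi(f)=\int\ee^{\ima tQ}\Phi(f(t,\cdot))\ee^{-\ima tQ}\dd t$. Commutators with $H$ act as derivatives on $f$, so \eqref{eq:formbound} yields
\begin{equation}\label{eq:energybound}
\|(1+H)^r\Phi(f)\xi\|\le C_r\sum_{|\nu|\le r+1}\int\|\partial^\nu f(t,\cdot)\|_2\dd t\ \|(1+H)^{r+2}\xi\|.
\end{equation}
Thus the fields are tempered operator-valued distributions on $\D$.

By Proposition \ref{pr:covariance} they are covariant under $\B\ltimes\RR^3$. The fields $\phi$ and $F$ are scalars. The fields $\psi$ and $\chi$ have boost weights $\frac12$ and $-\frac12$, and a null rotation sends $\chi$ to $\chi+\alpha\psi$. This is the restriction to $\B$ of the spinor representation of $\mathrm{SL}(2,\RR)$.

We also note that $\ad D$ and $\ad D^*$ map fields to linear combinations of fields and their derivatives. Indeed, $[D,\chi]=[Q,\phi]$, $[D,F]=[Q,\psi]-\ell\chi$ and $[D^*,\chi]=[D^*,F]=0$.

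\subsection{Locality}
Let $\P_\pm$ be the set of operators of definite parity which, together with their formal adjoints, preserve $\D$ and commute weakly with $\M_\mp$.

\begin{lemma}\label{lm:wedge}
The sets $\P_+$ and $\P_-$ commute. Fields smeared in $\WR$ belong to $\P_+$, and those smeared in $\WL$ belong to $\P_-$.
\end{lemma}
\begin{proof}
Let $Y\in\P_+$. The rule $a\xi\mapsto\pm aY\xi$ for $a\in\M_-$, $\xi\in\D$ defines a restriction of $(Y^\dagger)^*$. Its closure is affiliated with the commutant of $\M_-$, which is $\M_+$. Truncating the polar decomposition, we obtain $Y_\nu\in\M_+$ with $Y_\nu\to Y$ and $Y_\nu^*\to Y^\dagger$ on $\D$. Hence $Y$ commutes with $\P_-$.

Next we show that $[D^*,Y]\in\P_+$. Let $a\in\M_-$ be smeared over negative $x$-translations, and form $a_f$ as in Definition \ref{df:causal}. Such elements preserve $\D$ and span a strongly dense subspace of $\M_-$. By Theorem \ref{th:LW} for $\theta=0$ and $\theta=\frac\pi2$, both $a_f$ and $[D^*,a_f]$ lie in $\P_-$. By the Jacobi identity $[D^*,Y]$ commutes with $a_f$, hence weakly with all of $\M_-$.

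Let $f\in C_c^\infty(\WR)$. By Theorem \ref{th:LW}, $\psi(f)$ and $\phi(\partial_xf)$ lie in $\P_+$. With $\rho_+$ as in Lemma \ref{lm:approx}, the function
\[
f(t,x,y)-L^{-1}\rho_+(x/L)\int f(t,x',y)\dd x'
\]
belongs to $\partial_xC_c^\infty(\WR)$. As $L\to\infty$ it converges to $f$ in the norms of \eqref{eq:energybound}, so $\phi(f)\in\P_+$. Applying $\ad D^*$, we obtain $\chi(f),F(f)\in\P_+$. The argument for $\WL$ is the same.
\end{proof}

\begin{proposition}\label{pr:locality}
Any two fields commute at spacelike separation.
\end{proposition}
\begin{proof}
If the two points have different $t$, they are separated by a wedge in the $\B\ltimes\RR^3$-orbit of $\WR$, and Lemma \ref{lm:wedge} applies. It remains to exclude a contribution supported at equal $t$.

We say that $\Phi$ has order $r$ if $(1+Q)^{-r}\Phi(f)$ and $(1+Q)^{-r}\Phi(f)^*$ map $\D$ continuously into $\F$ for every $f\in\Sch(\RR^2)$. Clearly $\psi$ has order $0$ and $F$ has order $\frac12$. For $\phi$ we decompose $f=\sum_{\nu\ge0}f_\nu$ smoothly, with $|p|\ge\frac12$ on $\supp\hat f_0$ and $|p|\sim2^{-\nu}$ on $\supp\hat f_\nu$. The Fock space formula for $\phi$ and its definition as a commutator give respectively
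\[
\|\phi(f_\nu)\xi\|\le C\|(1+N)^{\frac12}\xi\|,\qquad \|(1+Q)^{-\frac12}\phi(f_\nu)\xi\|\le C2^{-\nu/2}\|(1+Q)^{\frac12}\xi\|.
\]
The same holds for the adjoint. Taking geometric means and summing over $\nu$, we see that $\phi$ has order $\frac14$. Hence $\chi$ has order $\frac34$.

Let $\Phi$ be $\phi$ or $\psi$, and let $\Phi'$ be any field. The sum of their orders is at most $1$. Take $f,f'\in C_c^\infty(\RR^2)$ whose supports have disjoint projections on the $y$-axis. For $\xi,\eta\in\D$ consider the distribution
\[
c(t,t')=\left\<\eta,\left[\Ad\ee^{\ima tQ}(\Phi(f)),\Ad\ee^{\ima t'Q}(\Phi'(f'))\right]\xi\right\>.
\]
The first term of the commutator has the form $\<u(t),(1+Q)\ee^{-\ima(t-t')Q}v(t')\>$ with smooth vector-valued functions $u,v$, and the second is analogous. Hence $c=\partial_tc_1+c_2$ with continuous $c_1,c_2$. This implies $c\cdot\vartheta((t-t')/s)\to0$ as $s\to0$, where $\vartheta$ is a cutoff function as before. But $c$ vanishes for small nonzero $t-t'$, so it vanishes near the diagonal.

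Thus $\phi$ and $\psi$ are local with respect to all fields. The Jacobi identity with $D^*$ gives the same for $\chi$ and $F$. Taking adjoints completes the proof.
\end{proof}

\subsection{Poincar\'e covariance and strict locality}
We can now state the main result.

\begin{theorem}\label{th:main}
Let $w$ be a superpotential which satisfies \eqref{eq:weak}. The representation of $\B\ltimes\RR^3$ on $\F$ extends to a positive energy representation $U$ of the double cover of the proper orthochronous Poincar\'e group, and the following hold.
\begin{enumerate}[{(}1{)}]
\item The scalar fields $\phi_j,F_j$ and the spinor fields $(\psi_j,\chi_j)$ satisfy the Wightman axioms. The vacuum $\Omega$ is unique and there is a mass gap.
\item There is a $U$-covariant, graded local net $\A$ of von Neumann algebras such that $\Omega$ is cyclic for $\A(O)$ for every double cone $O$. The algebra generated in $\WR$ is the free algebra $\M_+$.
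\end{enumerate}
In particular, the even part of $\A$ is a strictly local Haag-Kastler net on the even subspace of $\F$.
\end{theorem}
\begin{proof}
(1) The null plane fields $\psi(f)$, $\phi(\partial_xf)$ and their adjoints act continuously on $\bigcap_r\Dom P^r$, and $Q$ commutes with $P$. Hence their products applied to $\Omega$ are limits of products of smeared fields. It follows that $\Omega$ is cyclic. By Proposition \ref{pr:locality} and Lemma \ref{lm:lorentz}, the vacuum expectation values are covariant under $\mathrm{SL}(2,\RR)$. This defines $U$ \cite{SW}. It preserves $\D$, because every momentum component is $H$-bounded. Uniqueness of the vacuum and the mass gap follow from Corollary \ref{cr:gap}.

(2) For a wedge $W=g\WR$ we put $\M(W)=\Ad U(g)(\M_+)$. This is well defined, because the stabilizer of $\WR$ preserves $\M_+$. By a generator we mean a Poincar\'e transform of $\psi(f)$ or of the self-adjoint operator $\phi(\partial_xf)+\phi(\partial_xf)^*$, where $f\in C_c^\infty(\RR^2)$. By the $P$-bounds, $\D$ is a core for every generator.

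A generator supported in the closure of $W$ is a limit on $\D$ of fields smeared in $W$. By Lemma \ref{lm:wedge} and covariance it commutes weakly with the commutant of $\M(W)$. Since $\D$ is a core, it is affiliated with $\M(W)$. In particular $\M_-\subset\M(\WL)$. The same argument with $\P_-$ shows that the rotated generators of $\M_+$ are affiliated with $\M_-$. Thus $\M(\WL)=\M_-$, and opposite wedges have commuting algebras.

The net $\A(O)=\bigcap_{W\supset O}\M(W)$ is therefore isotonous, covariant and local. All generators supported in $O$ are affiliated with $\A(O)$, which gives the statement about $\WR$. The translates of the generators in any small open subset of the null plane generate all bounded operators on $\F$. The Reeh-Schlieder argument \cite{Haag96} now shows that $\Omega$ is cyclic for $\A(O)$.
\end{proof}

\begin{remark}
The relations $[D,D^*]=Q$, $[K,K^*]=P$, $[D,K]=P_y+\ima Z$ and $[D,K^*]=0$ form the $\mathcal N=2$ supersymmetry algebra with central charge $Z$. The inequality in \eqref{eq:covariance} is the BPS bound.
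\end{remark}

\section{Particles and scattering in the XYZ model}\label{scattering}
In this section we take
\[
w=gz_1z_2z_3,\qquad(\s_1,\s_2,\s_3)=(m,m,-2m),
\]
with small $g>0$. The model has a $\mathrm U(1)^2$ symmetry. The particles of the three species have charges $(1,0)$, $(0,1)$, $(-1,-1)$, and $Z$ is $m$ times the sum of the two charges.

We write $X=gX_1$. The explicit cores show that $D$ converges to $D_0$ as $g\to0$. Hence $Q\to Q_0$ in the strong resolvent sense. The constants in Corollary \ref{cr:gap}, \eqref{eq:formbound} and \eqref{eq:energybound} are uniform in $g$.

\subsection{One-particle states}
\begin{proposition}\label{pr:particles}
For small $g$, in each of the charge sectors $(1,0)$ and $(0,1)$, the spectrum of $M$ in $[0,\frac32m]$ consists of the eigenvalue $m$. It carries one boson and one fermion.
\end{proposition}
\begin{proof}
By Corollary \ref{cr:gap} the corresponding subspace of $\K$ has dimension at most $2$. It is nonzero for small $g$ by strong resolvent convergence.

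Put $D'=D-AP^{-1}K^*$. By \eqref{eq:susy} it is nilpotent, it anticommutes with $K$ and $K^*$, and $[D',D'^*]=(M^2-Z^2)/P$. At fixed total momentum, $K$ generates a copy of the canonical anticommutation relations. On an eigenspace with $M>m$ the operator $D'$ would generate a second copy, and the dimension would be at least $4$. Hence $M=m$, and $K$ pairs one boson with one fermion.
\end{proof}

Thus Haag-Ruelle theory \cite{Haag96} applies to these particles. From now on we use Cartesian coordinates, with energy-momentum $q=(q_0,\bq)$, and we put $\omega(\bq)=(m^2+\bq^2)^{\frac12}$. Let $j=-(\Box+m^2)\phi_1$.

\begin{lemma}\label{lm:current}
It holds that $j=[K^*,[D,F_1]]$, and $F_1/g$ satisfies \eqref{eq:energybound} uniformly in $g$. Let $f,f'\in\Sch(\RR^3)$ have compactly supported Fourier transforms. As $g\to0$, the vector $g^{-1}j(f)\psi_2(f')\Omega$ converges weakly to the vector $j_0(f)\psi_2(f')\Omega$ of the free theory, where $j_0$ is a nonzero multiple of $[K^*,[D_0,\phi_2^*\phi_3^*]]$.
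\end{lemma}
\begin{proof}
We have $F_1=[D^*,[K,\phi_1]]$ and $[D,\phi_1]=[K^*,\phi_1]=0$. The supersymmetry algebra gives
\[
[K^*,[D,F_1]]=(\ad P\ad Q-\ad A^*\ad A)\phi_1=j.
\]

For $f\in\Sch(\RR^2)$ let $T(f)=[X_1^*,\psi_1(f)]$. It is a sum of odd quadratic Wick monomials, each of which is bounded by $C_r\|f\|_2$ on $\F_r$. The anticommutator of such a monomial with its adjoint has degree at most two. Hence $T(f)$ and $T(f)^*$ are bounded by $C\|f\|_2(1+N)^{\frac12}$.

The operator $\ee^{X^*}\psi_1(f)\ee^{-X^*}=\psi_1(f)+gT(f)$ anticommutes with $D^*$ on $\Co_*$, because $[D_0^*,\psi_1(f)]=0$. By Proposition \ref{pr:closure} we obtain
\begin{equation}\label{eq:F}
F_1(f)=-g[D^*,T(f)]
\end{equation}
as forms on $\D$. Corollary \ref{cr:gap} now gives \eqref{eq:formbound}, and hence \eqref{eq:energybound}, for $F_1/g$.

By \eqref{eq:F}, a scalar product with $g^{-1}j(f)\psi_2(f')\Omega$ is a finite sum of terms
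\[
\int\<\eta_g(t),T(f(t,\cdot))\xi_g(t)\>\dd t .
\]
After the insertion of a smooth energy cutoff, the vectors $\eta_g(t),\xi_g(t)$ have uniformly bounded energy. They converge in norm, by the strong resolvent convergence of $S_\theta$. Since $\|N^{\frac12}\xi_g(t)\|$ is uniformly bounded, the integrals converge. At $g=0$ the Jacobi identity gives $-[D_0^*,T(f)]=[V^*/g,\psi_1(f)]$, which is a nonzero multiple of $(\phi_2^*\phi_3^*)(f)$.
\end{proof}

\subsection{Nontrivial scattering}
The idea of the following proof is that trivial scattering forces the matrix elements of $j$ to vanish to second order at the two-particle threshold. In the limit $g\to0$ they vanish only to first order.

\begin{theorem}\label{th:scattering}
For all sufficiently small $g>0$ the S-matrix is nontrivial. More precisely, there is an incoming state of a boson of charge $(1,0)$ and a fermion of charge $(0,1)$ which differs from the outgoing state with the same one-particle wave functions.
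\end{theorem}
\begin{proof}
{\it Step 1: wave operators.} Let $\hat f$ be supported in a small neighbourhood of $(m,\mathbf 0)$ and equal to $1$ near this point. Put $G_1=\phi_1(f)$ and $G_2=\psi_2(f)$. Let $B$ be the field $j$ smeared with $\hat f/(q_0+\omega)$. Equivalently, it is $\phi_1$ smeared with $(q_0-\omega)\hat f$. By Proposition \ref{pr:particles}, $G_1\Omega$ and $G_2\Omega$ are one-particle vectors and $B\Omega=0$. On vectors of bounded energy, the commutators between spatial translates of these operators and their adjoints decrease rapidly.

For a function $u(\mathbf p_1,\mathbf p_2)$ with inverse Fourier transform $\check u$, we put
\[
Ju=\int G_1(\bx)v(\bx)\dd\bx,\qquad v(\bx)=\int\check u(\bx,\bx')G_2(\bx')\Omega\dd\bx'.
\]
We have $G_1(\bx)^*v(\bx')=0$, because this vector has nonzero charge and energy below the gap. Therefore
\[
\|Ju\|^2=\iint\<v(\bx),[G_1(\bx)^*,G_1(\bx')]v(\bx')\>\dd\bx\dd\bx'\le C\int\|v(\bx)\|^2\dd\bx\le C\|u\|_2^2 .
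\]

As in \cite{AH67}, we consider the vector-valued function
\[
\Xi(\br)=\int\ee^{-\ima\br\cdot\bx}\,[B(-\bx/2),G_2(\bx/2)]\Omega\dd\bx .
\]
It is smooth, and by Lemma \ref{lm:current} each of its derivatives has norm $O(g)$. Its values have energy-momentum in a fixed compact set. They have $Z=2m$, hence $M\ge2m$ by \eqref{eq:covariance}.

We disintegrate $\F$ over the energy-momentum spectrum with a measure $\nu$, and write $\Xi(\br;q)$ for the components. By the Sobolev inequality, $\Xi(\,\cdot\,;q)$ is smooth for almost every $q$. Its $C^2$-norm $\kappa(q)$ on a fixed large disc satisfies
\begin{equation}\label{eq:kappa}
\int\kappa(q)^2\dd\nu(q)\le Cg^2.
\end{equation}
Let $H_0$ be the multiplication by $\omega(\mathbf p_1)+\omega(\mathbf p_2)$. In $HJ-JH_0$ the operator $G_1$ gets replaced by $B$. Up to a normalization constant, this gives
\begin{equation}\label{eq:cook}
\left((HJ-JH_0)u\right)(q)=\int u(\tfrac12\bq-\br,\tfrac12\bq+\br)\,\Xi(\br;q)\dd\br .
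\end{equation}
The function $E_\bq(\br)=\omega(\frac12\bq-\br)+\omega(\frac12\bq+\br)$ is even and strictly convex. It has a nondegenerate minimum $(4m^2+\bq^2)^{\frac12}$ at $\br=0$.

Let $u\in C_c^\infty$ vanish near $\{\mathbf p_1=\mathbf p_2\}$. By \eqref{eq:cook} and integration by parts in $\br$, the derivative of $\ee^{\ima\tau H}J\ee^{-\ima\tau H_0}u$ decreases rapidly in $\tau$. The limits for $\tau\to\pm\infty$ are the Haag-Ruelle scattering states.

{\it Step 2: consequences of trivial scattering.} Assume that the two limits agree for all such $u$. Integrating the derivative over $\tau$, we get
\[
\int\delta(q_0-E_\bq(\br))\,u(\tfrac12\bq-\br,\tfrac12\bq+\br)\,\Xi(\br;q)\dd\br=0.
\]
Hence, for almost every $q$ of mass $M(q)>2m$, the function $\Xi(\,\cdot\,;q)$ vanishes on the curve $E_\bq=q_0$. Every line through the origin meets this curve in two opposite points, at distance at most $C(M(q)-2m)^{\frac12}$. Taylor's formula gives
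\begin{equation}\label{eq:threshold}
\|\nabla\Xi(0;q)\|\le C\,(M(q)-2m)^{\frac12}\,\kappa(q).
\end{equation}

This inequality also holds on the shell $M(q)=2m$, if $2m$ is an eigenvalue of $M$. Indeed, by covariance $\nu$ is then equivalent to $\mathrm d\bq$ on this shell. By \eqref{eq:cook}, the fiber of $J$ over $q$ has the kernel $\Xi(\br;q)/(q_0-E_\bq(\br))$ for $\br\neq0$. As $J$ is bounded, each component of $|\br|^{-2}\Xi(\br;q)$ is square integrable near $0$, for almost every $q$. In two dimensions this forces $\Xi(0;q)=0$ and $\nabla\Xi(0;q)=0$.

Let $0\le\vartheta_\delta\le1$ be a continuous function which equals $1$ at $2m$ and vanishes beyond $2m+\delta$. From \eqref{eq:kappa} and \eqref{eq:threshold} we conclude that
\begin{equation}\label{eq:small}
\left\|\vartheta_\delta(M)\,g^{-1}\nabla\Xi(0)\right\|\le C\delta^{\frac12},
\end{equation}
with $C$ independent of $g$ and $\delta$.

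{\it Step 3: the free limit.} Suppose that the assumption of Step 2 holds along a sequence $g\to0$. By Lemma \ref{lm:current} and dominated convergence, $g^{-1}\nabla\Xi(0)$ converges weakly to $\nabla\Xi_0(0)$, where $\Xi_0$ is defined with $j_0$ in the free theory. The operators $\vartheta_\delta(M)$ converge strongly, so \eqref{eq:small} holds for the limit.

By the choice of $\supp\hat f$, only one term of $j_0$ contributes to $\Xi_0$. It turns the particle of species $2$ into an antiparticle of species $3$, whose mass is exactly $2m$. Letting $\delta\to0$, we therefore obtain $\nabla\Xi_0(0)=0$.

On the other hand, $\Xi_0$ can be computed. On $\F_1$ we have $D_0=\beta K^*$, where $\beta=(k+\ima Z)/p$. Since $(K^*)^2=0$, the one-particle kernel of $j_0$ is a nonzero multiple of
\[
(\beta_{\mathrm{final}}-\beta_{\mathrm{initial}})\,K^*\phi_2^*\phi_3^*K^*.
\]
The kernel of $K^*\phi_2^*\phi_3^*K^*$ from the fermion of species $2$ to the antifermion of species $3$ vanishes nowhere. For both states $Z$ equals the mass, so $\beta$ is the same function of the velocity. It is a diffeomorphism from the space of velocities onto the upper half-plane.

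The initial momentum is $\frac12\bq+\br$ and the final one is $\bq$, so the velocities agree exactly at $\br=0$. Thus $\beta_{\mathrm{final}}-\beta_{\mathrm{initial}}$ vanishes at $\br=0$ with nonzero gradient. Hence $\nabla\Xi_0(0;q)\ne0$ for small $\bq$, a contradiction.
\end{proof}

\section{Outlook}\label{outlook}
We obtained interacting, strictly local nets in three dimensions from a free wedge algebra and one semigroup of Longo-Witten endomorphisms. The restriction \eqref{eq:weak} comes from the sectoriality of $\tilde N$. The primitive $X$ and the approximations of Section \ref{endomorphisms} exist at every coupling. It is open whether $\Co$ remains a core for $D$ at strong coupling. This would be the first step towards the critical Wess-Zumino models, where the real masses vanish.

Asymptotic completeness is open as well. The bound of the lightfront particle number by the mass may be useful for this problem.

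In four dimensions the proof of Lemma \ref{lm:X} breaks down, because $\int|\ell|^{-2}\dd^2k$ diverges logarithmically. This corresponds to the infinite wave function renormalization of perturbation theory. Supersymmetric gauge theories in three dimensions seem to be a more accessible next step, although the Gauss law will require a different null plane algebra.

\appendix
\section{A Lemma on Lorentz covariance}
The group $\B$ is the three-dimensional analogue of the group of very special relativity \cite{CG06}. The following statement is closely related to the finite covariance theorem of \cite{BEG67}. We give a direct proof.

\begin{lemma}\label{lm:lorentz}
Consider finitely many tempered, translation covariant, graded local fields on $\RR^{2+1}$ which satisfy the spectrum condition. Suppose that their components carry a finite-dimensional representation of $\mathrm{SL}(2,\RR)$, and that their vacuum expectation values are covariant under its restriction to $\B$. Then these are covariant under $\mathrm{SL}(2,\RR)$.
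\end{lemma}
\begin{proof}
We collect the $r$-point functions into one distribution with values in a finite-dimensional representation $\varrho$, which extends to $\mathrm{SL}(2,\CC)$. In the difference variables, this distribution is the boundary value of a function which is holomorphic in the tube $\mathcal T=(\RR^3-\ima V_+)^{r-1}$. The reversed order of the fields gives a function on $-\mathcal T$. By locality, the two boundary values agree up to a fixed sign when all points are mutually spacelike.

The edge-of-the-wedge theorem \cite{SW} gives one holomorphic function $\mathcal W$ on a connected open set $\mathcal O$ which contains $\pm\mathcal T$ and these real configurations. For $\lambda\in\mathfrak{sl}(2,\CC)$ put
\[
(\mathcal L_\lambda\mathcal W)(z)=\frac{\mathrm d}{\mathrm ds}\,\varrho(\ee^{-s\lambda})\mathcal W(\ee^{s\lambda}z)\Big|_{s=0}.
\]
This is complex linear in $\lambda$. By assumption it vanishes for $\lambda$ in the complexified Lie algebra $\mathfrak b$ of $\B$, which is a Borel subalgebra.

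Let $z^0$ be the configuration in which all differences equal the same spatial unit vector. Let $\mathrm{SU}(2)$ act by Euclidean rotations. On the orbit of $z^0$, all differences equal one vector $(\ima a_0,\mathbf a)$ with $a_0^2+\mathbf a^2=1$. If $a_0\ne0$, the configuration lies in $\pm\mathcal T$. If $a_0=0$, it is real and its points are mutually spacelike. Hence the orbit lies in $\mathcal O$. By compactness, so does the orbit of every $z$ near $z^0$.

For such $z$ the function $g\mapsto\varrho(g)^{-1}\mathcal W(gz)$ is smooth on $\mathrm{SU}(2)$, and it is annihilated by $\mathfrak b$ in the left regular representation. Each of its Peter-Weyl components is then zero or a highest weight vector of weight zero. So the function is constant. Thus $\mathcal L_\lambda\mathcal W=0$ near $z^0$ for all $\lambda$, and hence on $\mathcal O$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACMV17} M.~Aganagic, K.~Costello, J.~McNamara and C.~Vafa. Topological Chern-Simons/matter theories. arXiv:1706.09977.

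\bibitem{AL17} S.~Alazzawi and G.~Lechner. Inverse scattering and local observable algebras in integrable quantum field theories. {\em Comm. Math. Phys.} 354:913--956, 2017.

\bibitem{AH67} H.~Araki and R.~Haag. Collision cross sections in terms of local observables. {\em Comm. Math. Phys.} 4:77--91, 1967.

\bibitem{BT15} M.~Bischoff and Y.~Tanimoto. Integrable QFT and Longo-Witten endomorphisms. {\em Ann. Henri Poincar\'e} 16:569--608, 2015.

\bibitem{Borchers92} H.-J.~Borchers. The CPT-theorem in two-dimensional theories of local observables. {\em Comm. Math. Phys.} 143:315--332, 1992.

\bibitem{BEG67} J.~Bros, H.~Epstein and V.~Glaser. On the connection between analyticity and Lorentz covariance of Wightman functions. {\em Comm. Math. Phys.} 6:77--100, 1967.

\bibitem{BL92} J.~Br\"uning and M.~Lesch. Hilbert complexes. {\em J. Funct. Anal.} 108:88--132, 1992.

\bibitem{BG07} D.~Buchholz and H.~Grundling. Algebraic supersymmetry: a case study. {\em Comm. Math. Phys.} 272:699--750, 2007.

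\bibitem{BLS11} D.~Buchholz, G.~Lechner and S.~J.~Summers. Warped convolutions, Rieffel deformations and the construction of quantum field theories. {\em Comm. Math. Phys.} 304:95--123, 2011.

\bibitem{CG06} A.~G.~Cohen and S.~L.~Glashow. Very special relativity. {\em Phys. Rev. Lett.} 97:021601, 2006.

\bibitem{CDG23} K.~Costello, T.~Dimofte and D.~Gaiotto. Boundary chiral algebras and holomorphic twists. arXiv:2005.00083.

\bibitem{Driessler77} W.~Driessler. On the structure of fields and algebras on null planes I, II. {\em Acta Phys. Austriaca} 46:63--96 and 163--196, 1977.

\bibitem{FO76} J.~S.~Feldman and K.~Osterwalder. The Wightman axioms and the mass gap for weakly coupled $(\phi^4)_3$ quantum field theories. {\em Ann. Physics} 97:80--135, 1976.

\bibitem{Foit83} J.~J.~Foit. Abstract twisted duality for quantum free Fermi fields. {\em Publ. Res. Inst. Math. Sci.} 19:729--741, 1983.

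\bibitem{Glimm68} J.~Glimm. Boson fields with the $:\!\Phi^4\!:$ interaction in three dimensions. {\em Comm. Math. Phys.} 10:1--47, 1968.

\bibitem{Haag96} R.~Haag. {\em Local quantum physics}. Springer, second edition, 1996.

\bibitem{JLW88} A.~Jaffe, A.~Lesniewski and J.~Weitsman. The two-dimensional, $N=2$ Wess-Zumino model on a cylinder. {\em Comm. Math. Phys.} 114:147--165, 1988.

\bibitem{Kato} T.~Kato. {\em Perturbation theory for linear operators}. Springer, second edition, 1976.

\bibitem{Lechner08} G.~Lechner. Construction of quantum field theories with factorizing S-matrices. {\em Comm. Math. Phys.} 277:821--860, 2008.

\bibitem{LW11} R.~Longo and E.~Witten. An algebraic construction of boundary quantum field theory. {\em Comm. Math. Phys.} 303:213--232, 2011.

\bibitem{MS76} J.~Magnen and R.~S\'en\'eor. The infinite volume limit of the $\phi^4_3$ model. {\em Ann. Inst. H. Poincar\'e A} 24:95--159, 1976.

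\bibitem{MSS95} Y.~Matsumura, N.~Sakai and T.~Sakai. Mass spectra of supersymmetric Yang-Mills theories in $1+1$ dimensions. {\em Phys. Rev. D} 52:2446--2461, 1995.

\bibitem{MTW22} V.~Morinelli, Y.~Tanimoto and B.~Wegener. Modular operator for null plane algebras in free fields. arXiv:2107.00039.

\bibitem{Schroer05} B.~Schroer. Constructive proposals for QFT based on the crossing property and on lightfront holography. {\em Ann. Physics} 319:48--91, 2005.

\bibitem{SW} R.~F.~Streater and A.~S.~Wightman. {\em PCT, spin and statistics, and all that}. Benjamin, 1964.

\bibitem{Summers12} S.~J.~Summers. A perspective on constructive quantum field theory. arXiv:1203.3991.

\bibitem{Tanimoto14} Y.~Tanimoto. Construction of two-dimensional quantum field models through Longo-Witten endomorphisms. {\em Forum Math. Sigma} 2:e7, 2014.

\end{thebibliography}

\end{document}
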